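# Riesz transforms and resolvent estimates for the Stokes operator on convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Stokes operator $A$ with the no-slip condition on an arbitrary bounded convex domain in $\mathbb R^d$, $d\ge 2$. We prove that $-A$ generates a bounded analytic semigroup on $L^p_\sigma$ for every $1<p\le\infty$. For all $1<p<\infty$ we obtain $W^{1,p}$ estimates, maximal regularity, a bounded $H^\infty$-calculus, and boundedness of the Riesz transform $\nabla A^{-1/2}$. At the endpoint, the Riesz transform maps the Hardy space $H^1$ to $L^1$. No smoothness of the boundary is assumed.

## 1. Introduction and statement of results

### 1.1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded convex domain and let $\Delta_D$ be its Dirichlet Laplacian. The heat semigroup is analytic on every $L^p(\Omega)$, and the Riesz transform satisfies
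$$\|\nabla(-\Delta_D)^{-1/2}f\|_p\simeq\|f\|_p,\qquad 1<p<\infty,$$
see [10, 25]. Convexity enters through the maximum principle, since every supporting half-space provides a barrier.

One can ask the same questions for the Stokes system
$$\lambda u-\Delta u+\nabla\pi=f-\operatorname{div}F,\qquad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
Here there is no maximum principle, and the pressure acts nonlocally. On smooth domains the Stokes semigroup is analytic on $L^p_\sigma$ for $1<p<\infty$ by Giga [17], and for $p=\infty$ by Abe and Giga [1]. Geng and Shen [13, 14] extended these results to $C^1$ domains and, if $d=2$, to Lipschitz domains.

On Lipschitz domains with $d\ge3$, Shen [27] proved analyticity for
$$\Big|\frac1p-\frac12\Big|<\frac1{2d}+\varepsilon. \tag{1.2}$$
In this range Kunstmann and Weis [19] obtained the $H^\infty$-calculus and Tolksdorf [28] identified the domain of the square root. For the stationary problem see [3]. Some restriction on $p$ is needed when re-entrant points are allowed, see Deuring [6].

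Convexity is expected to remove the restriction. Indeed, the Helmholtz projection of a convex domain is bounded on $L^p$ for all $1<p<\infty$ [12], and the stationary system is well understood on convex polyhedra in $\mathbb R^3$ [5, 18, 21]. However, for general convex domains with $d\ge 3$ we know of no resolvent or Riesz transform estimates beyond the Lipschitz range (1.2).

The aim of this paper is to prove these estimates for all exponents and in all dimensions.

### 1.2. Assumptions and notation

Throughout, $d\ge2$ and $\Omega\subset\mathbb R^d$ is open, bounded and convex. After a dilation we may assume that
$$\operatorname{diam}\Omega=1,\qquad B(x_*,r_0)\subset\Omega. \tag{1.3}$$
Functions on $\Omega$ are extended by zero. Functions on $\mathbb R^d$ are restricted to $\Omega$ when they are used as data.

Let $C^\infty_{c,\sigma}(\Omega)$ be the space of smooth, compactly supported, divergence-free fields. For $1<p<\infty$ denote its closures in $L^p$ and $W^{1,p}$ by $L^p_\sigma$ and $W^{1,p}_{0,\sigma}$. Dilating and mollifying, one sees that these spaces consist of all divergence-free fields in $L^p(\mathbb R^d)$, respectively $W^{1,p}(\mathbb R^d)$, that vanish outside $\Omega$. Put $V=W^{1,2}_{0,\sigma}$ and $L^\infty_\sigma=L^\infty\cap L^2_\sigma$. Let $\mathbb P$ be the orthogonal projection onto $L^2_\sigma$.

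A field $u\in W^{1,p}_{0,\sigma}$ solves (1.1) if
$$\lambda\int u\cdot\bar v+\int\nabla u:\nabla\bar v=\int f\cdot\bar v+\int F:\nabla\bar v,\qquad v\in C^\infty_{c,\sigma}(\Omega). \tag{1.4}$$
The Stokes operator $A_p$ on $L^p_\sigma$ is defined by $A_pu=f$ whenever (1.4) holds with $\lambda=0$, $F=0$ and $f\in L^p_\sigma$. The operator $A=A_2$ is positive and self-adjoint, and $\|A^{1/2}u\|_2=\|\nabla u\|_2$. Thus the Riesz transform
$$\mathcal R=\nabla A^{-1/2}\mathbb P$$
is a contraction on $L^2$.

Fix $\theta\in(0,\pi/4)$ and let
$$\Sigma=\{0\}\cup\{\lambda\ne0:|\arg\lambda|<\pi-\theta\}.$$
Notice that
$$|\lambda a+b|\ge c_\theta(|\lambda|a+b),\qquad \lambda\in\Sigma,\ a,b\ge0. \tag{1.5}$$

### 1.3. Results

Our first result covers the resolvent problem and, for $\lambda=0$, the stationary one.

**Theorem A.** *Let $1<p<\infty$, $\lambda\in\Sigma$ and $f,F\in L^p(\Omega)$. Then (1.1) has a unique solution $u\in W^{1,p}_{0,\sigma}$, and*
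$$(1+|\lambda|)\|u\|_p+(1+|\lambda|)^{1/2}\|\nabla u\|_p\le C\big(\|f\|_p+(1+|\lambda|)^{1/2}\|F\|_p\big),$$
*where $C=C(d,r_0,\theta,p)$. The operator $-A_p$ generates a bounded analytic semigroup of angle $\pi/2$, and $A_p$ has maximal $L^q$-regularity for $1<q<\infty$.*

The estimate for $u$ persists at $p=\infty$.

**Theorem B.** *Let $\lambda\in\Sigma$, $f\in L^\infty_\sigma$ and $F\in L^\infty(\Omega)$. Then the solution of (1.1) satisfies*
$$(1+|\lambda|)\|u\|_\infty\le C\big(\|f\|_\infty+(1+|\lambda|)^{1/2}\|F\|_\infty\big),$$
*where $C=C(d,r_0,\theta)$. In particular, the Stokes semigroup is a bounded analytic semigroup on $L^\infty_\sigma$, not necessarily strongly continuous at zero.*

Next we turn to the Riesz transform and the functional calculus.

**Theorem C.** *Let $1<p<\infty$. Then $\mathcal R$ is bounded on $L^p$, the domain of $A_p^{1/2}$ is $W^{1,p}_{0,\sigma}$, and*
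$$C^{-1}\|\nabla u\|_p\le\|A_p^{1/2}u\|_p\le C\|\nabla u\|_p.$$
*Moreover, $\|m(A)\mathbb Pf\|_p\le C\|m\|_\infty\|f\|_p$ for every bounded holomorphic function $m$ on $\{|\arg z|<2\theta\}$.*

Let $H^1(\mathbb R^d)$ denote the real Hardy space. The next theorem imposes no cancellation on the data at the boundary, since only $f|_\Omega$ matters.

**Theorem D.** *The Riesz transform $\mathcal R$ extends to a bounded operator from $H^1(\mathbb R^d)$ to $L^1(\Omega)$, with norm at most $C(d,r_0)$.*

All four theorems rest on one boundary estimate, Proposition 2.6, which is uniform in $\lambda$. Around a boundary point, a convex set is close to a cone at all but a bounded number of scales. At conical scales far below $|\lambda|^{-1/2}$ we compare (1.1) with the stationary Stokes system. At conical scales far above $|\lambda|^{-1/2}$ we compare it with the Neumann problem for the Laplacian. Both limit problems satisfy a Liouville theorem in convex cones.

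Several of the ideas come from earlier work. The choice of test functions in a cone follows Kozlov, Maz'ya and Schwab [18], who treated $d=3$. Counting non-conical scales by a monotone quantity is the principle of quantitative stratification [4]. The passage from local estimates to $L^p$ bounds is Shen's method [25, 27].

The argument loses an arbitrarily small power of the scale. It therefore does not give bounded gradients or $W^{2,2}$ estimates. For questions of that type see [20].

**Organization of the paper.** Section 2 collects local estimates and other tools. Section 3 contains the proofs of Theorems A and B, and Section 4 those of Theorems C and D. Proposition 2.6 is proved in Section 5. Constants depend only on $d$, $r_0$, $\theta$ and the exponents involved. The notation $a\lesssim b$ means $a\le Cb$. For a ball $B$ we put
$$\langle g\rangle_{q,B}=\Big(\frac1{|B|}\int_B|g|^q\Big)^{1/q}.$$

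## 2. Preliminaries

### 2.1. Convex sets and the pressure

Let $\delta(y)=\operatorname{dist}(y,\partial\Omega)$. Convexity gives
$$|\{y\in\Omega\cap B(x,r):\delta(y)<h\}|\lesssim hr^{d-1}. \tag{2.1}$$

For $x\in\overline\Omega$ and $0<r\le1$, the convex set $D=D(x,r)=\Omega\cap B(x,r)$ contains a ball of radius $r_0r$. We use Bogovskii's theorem [11, Lemma III.3.1] in the following form. If $1<q<\infty$ and $g\in L^q(D)$ has mean zero, then $g=\operatorname{div}v$ for some $v\in W_0^{1,q}(D)$ with $\|\nabla v\|_q\le C(d,r_0,q)\|g\|_q$.

We call $u\in V$ a *$\lambda$-solution in a ball $B$* if (1.4) holds with $f=0$, $F=0$ for all $v\in C^\infty_{c,\sigma}(\Omega\cap B)$. For such $u$ we always write
$$U=|\nabla u|+|\lambda|^{1/2}|u|.$$
If $D=D(x,r)\subset B$, Bogovskii's theorem provides a pressure $\pi\in L^2(D)$ of mean zero such that
$$\lambda\int u\cdot\bar v+\int\nabla u:\nabla\bar v=\int\pi\operatorname{div}\bar v,\qquad v\in W^{1,2}_0(D), \tag{2.2}$$
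$$\|\pi\|_{L^2(D)}\lesssim\|\nabla u\|_{L^2(D)}+r|\lambda|\,\|u\|_{L^2(D)}. \tag{2.3}$$

### 2.2. Local estimates

In this subsection $\lambda\in\Sigma$, and the constants do not depend on $\lambda$. We begin with a Caccioppoli inequality, cf. [16].

**Lemma 2.4.** *Let $x\in\overline\Omega$, $r\le1/2$, and let $u$ be a $\lambda$-solution in $B(x,2r)$. Then*
$$\int_{B(x,r)}|\nabla u|^2\lesssim(r^{-2}+|\lambda|)\int_{B(x,2r)}|u|^2.$$

*Proof.* Let $r\le\rho<\rho'\le2r$ and let $\chi$ be a cut-off function between $B(x,\rho)$ and $B(x,\rho')$. Take $v=\chi^2u$ in (2.2) on $D(x,\rho')$. By (2.3) and Young's inequality,
$$\int_{B(x,\rho)}|\nabla u|^2\le\frac12\int_{B(x,\rho')}|\nabla u|^2+C\,\frac{1+|\lambda|r^2}{(\rho'-\rho)^2}\int_{B(x,2r)}|u|^2.$$
The standard iteration over radii [15, Lemma V.3.1] removes the first term on the right. ∎

**Lemma 2.5.** *If $B=B(y,\rho)\subset\Omega$ and $u$ is a $\lambda$-solution in $B$, then*
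$$|u(y)|+\rho|\nabla u(y)|\lesssim\langle u\rangle_{2,B},\qquad|\nabla u(y)|\lesssim\langle\nabla u\rangle_{2,B}.$$

*Proof.* By scaling assume $\rho=1$. The vorticity $\Xi=\nabla u-(\nabla u)^T$ satisfies $(\lambda-\Delta)\Xi=0$ and $\|\Xi\|_{W^{-1,2}(B)}\lesssim\|u\|_{L^2(B)}$. By (1.5) we have $|\lambda+|\xi|^2|\gtrsim|\xi|^2$. Hence cutting off and taking the Fourier transform gains one interior derivative of $\Xi$, uniformly in $\lambda$.

Repeating this, we bound every Sobolev norm of $\Xi$ on $\frac12B$. Since $\Delta u=\operatorname{div}\Xi$, the first estimate follows. The argument uses only the equation in $B$, so it also applies to the derivatives of $u$. ∎

The following proposition is the main estimate of the paper. We prove it in Section 5.

**Proposition 2.6.** *Let $0<\beta<1$, $x\in\partial\Omega$ and $0<r\le R\le1$. If $u$ is a $\lambda$-solution in $B(x,R)$, then*
$$\langle U\rangle_{2,B(x,r)}\le C(d,r_0,\theta,\beta)\,(R/r)^\beta\,\langle U\rangle_{2,B(x,R)}.$$

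**Corollary 2.7.** *Let $B\subset\mathbb R^d$ be any ball, with radius $R$, and let $u$ be a $\lambda$-solution in $2B$. Then, for every $q<\infty$,*
$$\langle U\rangle_{q,B}\lesssim\langle U\rangle_{2,2B}, \tag{2.8}$$
$$\langle\nabla u\rangle_{1,B}\lesssim(1+|\lambda|R^2)^{-1/4}\langle U\rangle_{2,2B}. \tag{2.9}$$

*Proof.* We may assume that $B$ meets $\Omega$. If $R\ge1$, then $\Omega\subset2B$ and $u=0$. So let $R<1$. For $y\in B\cap\Omega$ put $\rho=\rho(y)=\min(\delta(y),R/4)$. We claim that
$$\langle U\rangle_{2,B(y,\rho)}\lesssim(R/\rho)^\beta\langle U\rangle_{2,2B}.$$
This is clear if $\rho=R/4$. Otherwise, let $y'$ be a boundary point nearest to $y$, and apply Proposition 2.6 to the balls $B(y',2\rho)\subset B(y',R/2)\subset2B$.

Lemma 2.5 now gives
$$U(y)\lesssim(R/\rho)^\beta\langle U\rangle_{2,2B},\qquad|\nabla u(y)|\lesssim\min\big(1,(|\lambda|^{1/2}\rho)^{-1}\big)(R/\rho)^\beta\langle U\rangle_{2,2B}.$$
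By (2.1), $\int_{B\cap\Omega}(R/\rho(y))^\gamma\,dy\lesssim|B|$ for $\gamma<1$. The choice $\beta=1/(2q)$ proves (2.8).

Estimate (2.9) is trivial if $|\lambda|R^2\le1$. Otherwise, bound the minimum by $(|\lambda|^{1/2}\rho)^{-1/2}$ and take $\beta=1/4$. ∎

### 2.3. A real-variable theorem

We need the following special case of a theorem of Shen, see [25] and [26, Theorem 4.2.3].

**Theorem 2.10.** *Let $2<p<q<\infty$, and let $\Phi\in L^2$ and $g\in L^p$ be supported in a ball of radius $1$. Suppose that for each ball $B$ there are functions $\Phi_B$, $\Psi_B$ with $|\Phi|\le\Phi_B+\Psi_B$ on $2B$ and*
$$\langle\Phi_B\rangle_{2,2B}\le N\langle g\rangle_{2,4B},\qquad\langle\Psi_B\rangle_{q,2B}\le N\big(\langle\Phi\rangle_{2,4B}+\langle g\rangle_{2,4B}\big).$$
*Then $\|\Phi\|_p\le C(d,p,q,N)(\|\Phi\|_2+\|g\|_p)$.*

A family of operators is *$\ell^2$-bounded on $L^p$* if
$$\Big\|\Big(\sum_i|T_ih_i|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_i|h_i|^2\Big)^{1/2}\Big\|_p$$
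for all finite selections $T_i$ from the family. For $1<p<\infty$ this is the same as $R$-boundedness. The property passes to adjoints on $L^{p'}$ and to integrals against measures of bounded total variation.

### 2.4. Dilations

For $y\in\Omega$ and $0<h\le1$ put $g^{y,h}(x)=g(x+h(x-y))$. By convexity, this operation preserves $L^2_\sigma$ and $V$. Fix a nonnegative $\eta\in C_c^\infty(B(x_*,r_0))$ with $\int\eta=1$, and define
$$J_hg=(1+h)^d\int\eta(y)\,g^{y,h}\,dy.$$
Integration by parts in $y$ shows that $J_h$ maps $L^2_\sigma$ to $V$, and that
$$\|J_hg\|_p+h\|\nabla J_hg\|_p\lesssim\|g\|_p,\qquad 2\le p\le\infty. \tag{2.11}$$
Moreover,
$$\partial_h\big[(1+h)^dg^{y,h}\big]=(1+h)^{d-1}\operatorname{div}\big(g^{y,h}\otimes(x-y)\big).$$
Integrating in $h$ and $y$ we get, for $g\in L^\infty_\sigma$,
$$g=J_hg+\operatorname{div}G,\qquad\|G\|_\infty\lesssim h\|g\|_\infty. \tag{2.12}$$

The next lemma is a form of Savaré's variational argument [24].

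**Lemma 2.13.** *For $u\in D(A)$, $z\in\mathbb R^d$, $f\in W^{1,2}(\mathbb R^d)$ and $0<h\le 1$ we have*
$$\|\nabla u(\cdot+z)-\nabla u\|_2^2\lesssim|z|\,\|Au\|_2\|\nabla u\|_2, \tag{2.14}$$
$$\|J_h\mathbb Pf-\mathbb Pf\|_2^2\lesssim h\,\|f\|_{W^{1,2}}\|f\|_2. \tag{2.15}$$

*Proof.* Since $d\ge2$, we have $\|\nabla u^{y,h}\|_2\le\|\nabla u\|_2$. Also $\|u^{y,h}-u\|_2\lesssim h\|\nabla u\|_2$. Therefore
$$\|\nabla(u^{y,h}-u)\|_2^2\le-2\operatorname{Re}(Au,u^{y,h}-u)\lesssim h\|Au\|_2\|\nabla u\|_2.$$
If $0<|z|\le r_0/2$, use this with $h=2|z|/r_0$ at the two points $y=x_*$ and $y=x_*-z/h$. Subtracting and changing variables gives (2.14). For larger $|z|$ use $\|\nabla u\|_2\lesssim\|Au\|_2$.

Similarly, $g=\mathbb Pf$ satisfies
$$\|g^{y,h}-g\|_2^2\le-2\operatorname{Re}(g,g^{y,h}-g)=-2\operatorname{Re}(f,g^{y,h}-g).$$
A change of variables moves the dilation onto $f$ and bounds the right side by $Ch\|f\|_{W^{1,2}}\|g\|_2$. Averaging in $y$ gives (2.15). ∎

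## 3. Proofs of Theorems A and B

For $\lambda\in\Sigma$ and $h=(f,F)\in L^2$, let $u\in V$ solve (1.1) with data $(|\lambda|^{1/2}f,F)$. Define
$$T_\lambda h=(|\lambda|^{1/2}u,\nabla u).$$
By (1.5) and the Lax–Milgram lemma, the operators $T_\lambda$ are well defined and uniformly bounded on $L^2$. Moreover $T_\lambda^*=T_{\bar\lambda}$. If $h$ vanishes on a ball, then $u$ is a $\lambda$-solution there, and $|T_\lambda h|\simeq U$.

### 3.1. Proof of Theorem A

We shall show that
$$\{T_\lambda:\lambda\in\Sigma\}\ \text{ is $\ell^2$-bounded on $L^p$ for }1<p<\infty. \tag{3.1}$$
By duality it suffices to treat $p>2$. Given finitely many $\lambda_i$ and $h_i$, put
$$\Phi=\Big(\sum|T_{\lambda_i}h_i|^2\Big)^{1/2},\qquad g=\Big(\sum|h_i|^2\Big)^{1/2}.$$
For a ball $B$ define $\Phi_B$ and $\Psi_B$ like $\Phi$, with $h_i$ replaced by $h_i\mathbf 1_{4B}$ and $h_i\mathbf 1_{(4B)^c}$, respectively.

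The $L^2$ bound gives $\langle\Phi_B\rangle_{2,4B}\lesssim\langle g\rangle_{2,4B}$. For $q>p$, Minkowski's inequality and (2.8) give
$$\langle\Psi_B\rangle_{q,2B}\lesssim\langle\Psi_B\rangle_{2,4B}\lesssim\langle\Phi\rangle_{2,4B}+\langle g\rangle_{2,4B}.$$
Since $\|\Phi\|_2\lesssim\|g\|_2\lesssim\|g\|_p$, Theorem 2.10 proves (3.1).

For $|\lambda|\ge1$ this is the estimate of Theorem A. For $|\lambda|\le1$, write $f=\operatorname{div}G$ in $\Omega$ with $\|G\|_p\lesssim\|f\|_p$, by integrating in one variable. Then use (3.1) and the Poincaré inequality.

For $p<2$ existence follows by density. Uniqueness follows by testing with solutions of the adjoint problem in $W^{1,p'}_{0,\sigma}$. Since $\theta$ is arbitrary, the semigroup is bounded analytic of angle $\pi/2$.

Finally, (3.1) says that $\{\lambda(\lambda+A_p)^{-1}:\lambda\in\Sigma\}$ is $R$-bounded. By the theorem of Weis [29], on a closed subspace of $L^p$ this implies maximal regularity. ∎

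### 3.2. An off-diagonal estimate

Denote $\mathcal C(x_0,R)=\{x:R\le|x-x_0|<2R\}$.

**Lemma 3.2.** *Let $2\le q<\infty$, let $h\in L^2$ be supported in $B(x_0,R/4)$, and write $T_\lambda h=(|\lambda|^{1/2}u,\nabla u)$. Then*
$$\int_{\mathcal C(x_0,R)}|\nabla u|\lesssim R^{d/q}(1+|\lambda|R^2)^{-1/4}\|h\|_{q'}.$$

*Proof.* Let $\widetilde{\mathcal C}=\{R/2\le|x-x_0|<3R\}$. If $h'$ is supported in $\widetilde{\mathcal C}$, then (2.8) and the $L^2$ bound give
$$\|T_{\bar\lambda}h'\|_{L^q(B(x_0,R/4))}\lesssim R^{d/q-d/2}\|h'\|_2.$$
By duality, $\|T_\lambda h\|_{L^2(\widetilde{\mathcal C})}\lesssim R^{d/q-d/2}\|h\|_{q'}$.

Cover $\mathcal C(x_0,R)$ by a bounded number of balls of radius $R/4$ whose doubles lie in $\widetilde{\mathcal C}$, and apply (2.9) to each of them. ∎

### 3.3. Proof of Theorem B

Fix $q=4d$. For $|\lambda|\le1$ the claim follows from Theorem A and the embedding $W_0^{1,q}\subset L^\infty$. Assume $|\lambda|>1$ and put $t=|\lambda|^{-1/2}$.

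**The case $f=0$.** Fix $x_0\in\Omega$. Split $F$ into its restriction to $B(x_0,4t)$ and its restrictions $F_k$ to $\mathcal C(x_0,2^kt)$, $k\ge2$. We use (3.1) for the first piece and the dual form of Lemma 3.2 for each $F_k$. This gives
$$\|T_\lambda(0,F)\|_{L^q(B(x_0,t))}\lesssim t^{d/q}\Big(1+\sum_{k\ge2}2^{kd/q-k/2}\Big)\|F\|_\infty\lesssim t^{d/q}\|F\|_\infty.$$
By the Sobolev inequality on $B(x_0,t)$,
$$|u(x_0)|\lesssim t^{1-d/q}\|T_\lambda(0,F)\|_{L^q(B(x_0,t))}\lesssim t\|F\|_\infty.$$

**The case $F=0$.** Let $v=J_tf$ and write $f=v+\operatorname{div}G$ as in (2.12). The field $u-v/\lambda\in V$ solves (1.1) with right side $\operatorname{div}(G+\nabla v/\lambda)$. By (2.11) and (2.12),
$$\|v\|_\infty\lesssim\|f\|_\infty,\qquad\|G+\nabla v/\lambda\|_\infty\lesssim t\|f\|_\infty.$$
The first case now gives $\|u\|_\infty\lesssim t^2\|f\|_\infty$. ∎

## 4. Proofs of Theorems C and D

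For $t>0$ let
$$S_t=t\nabla(1+t^2A)^{-1}\mathbb P.$$
By the spectral theorem,
$$\mathcal R=\frac2\pi\int_0^\infty S_t\,\frac{dt}t \tag{4.1}$$
strongly on $L^2$. With $\lambda=t^{-2}$, the function $S_tf$ is the second component of $T_\lambda(f,0)$. If $f=-\operatorname{div}F$, it is also the second component of $T_\lambda(0,F/t)$.

### 4.1. Proof of Theorem C

We use almost orthogonality, in the manner of [7] and [19]. Let $I=\sum_{j\ge0}\Delta_j$ be an inhomogeneous Littlewood–Paley decomposition on $\mathbb R^d$, with self-adjoint $\Delta_j$. Put $\Delta_j=0$ for $j<0$.

**Step 1: $L^2$ estimates.** We claim that, for $0<t\le1$,
$$\|\Delta_jS_t\|_{2\to2}+\|S_t\Delta_j\|_{2\to2}\lesssim\min\big(2^jt,(2^jt)^{-1}\big)^{1/3}. \tag{4.2}$$
Let $\|f\|_2=1$ and $u=t(1+t^2A)^{-1}\mathbb Pf$. Then $S_tf=\nabla u$ on $\mathbb R^d$, and
$$\|u\|_2\le t,\qquad\|\nabla u\|_2\le1,\qquad\|Au\|_2\le t^{-1}.$$

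Suppose $2^jt\le1$. Then $\|\Delta_j\nabla u\|_2\lesssim2^jt$. Next let $g=\mathbb P\Delta_jf$. Since $\|S_tv\|_2\le t\|\nabla v\|_2$ for $v\in V$, estimates (2.11) and (2.15) give
$$\|S_t\Delta_jf\|_2\le\|g-J_hg\|_2+t\|\nabla J_hg\|_2\lesssim(2^jh)^{1/2}+t/h.$$
The choice $h=t^{2/3}2^{-j/3}$ gives the bound $(2^jt)^{1/3}$.

Suppose $2^jt>1$, so that $j\ge1$. The kernel of $\Delta_j$ has mean zero, so (2.14) gives $\|\Delta_j\nabla u\|_2\lesssim(2^jt)^{-1/2}$. Also $\Delta_jf=-\operatorname{div}F$ with $\|F\|_2\lesssim2^{-j}$, hence $\|S_t\Delta_jf\|_2\lesssim(2^jt)^{-1}$. This proves (4.2).

**Step 2: the Riesz transform.** For $N\in\mathbb N$ and $i,l\in\mathbb Z$ put
$$S^{(k)}=\int_{2^{-k-1}}^{2^{-k}}S_t\,\frac{dt}t,\qquad Z_{i,l}=\sum_{k=0}^N\Delta_{k+i}S^{(k)}\Delta_{k+l}.$$
By (3.1) and the Littlewood–Paley inequalities, $\|Z_{i,l}\|_{q\to q}\le C_q$ for all $1<q<\infty$. By (4.2),
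$$\|Z_{i,l}\|_{2\to2}\lesssim2^{-(|i|+|l|)/6}.$$
Interpolation gives $\|Z_{i,l}\|_{p\to p}\lesssim2^{-\varepsilon(|i|+|l|)}$ for some $\varepsilon=\varepsilon(p)>0$. Thus $\sum_{k\le N}S^{(k)}=\sum_{i,l}Z_{i,l}$ is bounded on $L^p$, uniformly in $N$.

For $t\ge1$, Theorem A gives $\|S_t\|_{p\to p}\lesssim t^{-1}$. By (4.1), $\mathcal R$ is bounded on $L^p$.

**Step 3: the square root.** Step 2 shows that $D(A_p^{1/2})\subset W^{1,p}_{0,\sigma}$ and $\|\nabla u\|_p\lesssim\|A_p^{1/2}u\|_p$. Conversely, for $u\in C^\infty_{c,\sigma}(\Omega)$ and bounded $g$ we have
$$|(A^{1/2}u,g)|=|(\nabla u,\mathcal Rg)|\lesssim\|\nabla u\|_p\|g\|_{p'}.$$
As $A_p^{1/2}$ is closed, the opposite inclusion and inequality follow.

**Step 4: the functional calculus.** Assume $\|m\|_\infty=1$. Let $\psi(z)=z(1+z)^{-2}$ and $S^m_t=m(A)\psi(t^2A)\mathbb P$, so that
$$m(A)\mathbb P=2\int_0^\infty S_t^m\,\frac{dt}t.$$
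Write $S_t^m$ as a Cauchy integral over the rays $\arg z=\pm3\theta/2$. By (3.1), the family $\{S_t^m\}$ is $\ell^2$-bounded on $L^q$ for all $1<q<\infty$. By Theorem A,
$$\|S_t^m\|_{p\to p}\lesssim\int_0^\infty\frac{t^2\rho}{(1+t^2\rho)^2}\,\frac{d\rho}{1+\rho}\lesssim t^{-1}.$$
By the spectral theorem, $\|S_t^mf\|_2$ and $\|(S_t^m)^*f\|_2$ are both at most $\|S_tf\|_2$. Hence (4.2) holds for $S_t^m$, and the argument of Step 2 applies without change. ∎

### 4.2. Proof of Theorem D

By [22] it is enough to prove $\|\mathcal Ra\|_1\le C$ for every $L^2$-atom $a$, that is, for
$$\operatorname{supp}a\subset B(x_0,r),\qquad\|a\|_2\le r^{-d/2},\qquad\int a=0.$$
The $L^2$ bound gives $\int_{B(x_0,4r)}|\mathcal Ra|\lesssim1$.

Let $q=4d$. Then $\|a\|_{q'}\lesssim r^{-d/q}$. By Bogovskii's theorem in a ball, $a=-\operatorname{div}F$ with $F$ supported in $B(x_0,r)$ and $\|F\|_2\lesssim r\|a\|_2$. Hence $\|F\|_{q'}\lesssim r^{1-d/q}$.

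Let $R=2^kr$ with $k\ge2$. Applying Lemma 3.2 to both $(a,0)$ and $(0,F/t)$, we obtain
$$\int_{\mathcal C(x_0,R)}|S_ta|\lesssim2^{kd/q}\min(1,r/t)\,\min(1,t/R)^{1/2}.$$
Integrate against $dt/t$ over $(0,r)$, $(r,R)$ and $(R,\infty)$. By (4.1),
$$\int_{\mathcal C(x_0,R)}|\mathcal Ra|\lesssim2^{kd/q}(r/R)^{1/2}=2^{-k/4}.$$
Summation over $k$ finishes the proof. ∎

## 5. The boundary estimate

In this section we prove Proposition 2.6. We first establish two Liouville theorems. In both, $K\ne\mathbb R^d$ is a nonempty open convex cone with vertex $0$. We write $B_\rho=B(0,\rho)$ and $\Gamma=K\cap S^{d-1}$. After a rotation, $\Gamma$ lies in the hemisphere $\{\omega_d>0\}$.

### 5.1. The Stokes system in a cone

Let $W^{1,2}_0(\Gamma)$ be the space of functions, or tangent fields, of class $W^{1,2}(S^{d-1})$ that vanish outside $\Gamma$. Applied to such objects, $\nabla$ and $\operatorname{div}$ denote the covariant derivative and the divergence on the sphere.

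Let $\mathcal W$ be the Hilbert space of tangent fields $w\in W_0^{1,2}(\Gamma)$ with $\operatorname{div}w\in W_0^{1,2}(\Gamma)$. On $\mathcal W$ consider the Hermitian forms determined by
$$\mathfrak a(w,w)=\int|\nabla w|^2+|\operatorname{div}w|^2-(d-2)|w|^2,$$
$$\mathfrak b(w,w)=\int|\nabla\operatorname{div}w|^2-2d\,|\operatorname{div}w|^2,\qquad\mathfrak c(w,w)=\int|w|^2.$$

**Lemma 5.1.** *The forms $\mathfrak a,\mathfrak b,\mathfrak c$ are nonnegative, and $(\mathfrak a+\mathfrak b+\mathfrak c)(w,w)\simeq\|w\|_{\mathcal W}^2$.*

*Proof.* The sphere has Ricci curvature $d-2$. Integration by parts therefore gives
$$\mathfrak a(w,w)=\frac12\int|\nabla w+(\nabla w)^T|^2\ge0.$$

Let $\phi=\operatorname{div}w$. This function has mean zero and vanishes outside the upper hemisphere. Write $\phi=\phi_0+\phi_1$, where $\phi_0$ is the average of $\phi$ over the orthogonal maps that fix $e_d$. The two parts are orthogonal, both in $L^2$ and for the Dirichlet integral.

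Extend $\phi_0$ evenly and $\phi_1$ oddly across the equator. Both extensions are orthogonal to $1,\omega_1,\dots,\omega_d$. The next eigenvalue of the sphere is $2d$, so $\int|\nabla\phi_i|^2\ge2d\int|\phi_i|^2$ for $i=0,1$. Thus $\mathfrak b\ge0$.

The norm equivalence follows from
$$(\mathfrak a+(d-1)\mathfrak c)(w,w)=\|w\|_{W^{1,2}}^2+\|\phi\|_2^2,\qquad\|\nabla\phi\|_2^2=\mathfrak b(w,w)+2d\|\phi\|_2^2.\qquad∎$$

**Proposition 5.2.** *Let $u\in W^{1,2}_{\rm loc}(\mathbb R^d)$ be divergence-free and vanish outside $K$. Assume that $\int\nabla u:\nabla\bar v=0$ for all $v\in C^\infty_{c,\sigma}(K)$, and that for some $0<\beta<1$*
$$\int_{B_\rho}|\nabla u|^2\le C\rho^{d-2\beta},\qquad\rho\ge1.$$
*Then $u=0$.*

*Proof.* The equation extends to all compactly supported divergence-free $v\in W^{1,2}(\mathbb R^d)$ that vanish outside $K$. Indeed, such a field can be translated into $K$ and mollified.

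**Step 1: polar coordinates.** Put $\nu=(d-2)/2$ and write
$$u(e^s\omega)=e^{-\nu s}\big(a(s,\omega)\,\omega+w(s,\omega)\big),$$
where $a$ is scalar and $w$ is tangent to the sphere. Let $\kappa=d/2-\beta$. By the growth assumption and the Poincaré inequality on the hemisphere,
$$\int_s^{s+1}\big(\|a\|_{W^{1,2}}^2+\|w\|_{W^{1,2}}^2\big)\lesssim e^{2\kappa|s|},\qquad s\in\mathbb R.$$
The problem is invariant under translations in $s$. After mollifying in $s$, we may assume that $a$ and $w$ are smooth with values in $W_0^{1,2}(\Gamma)$, and that all their $s$-derivatives are $O(e^{\kappa|s|})$.

Denote
$$P=\frac d2+\partial_s,\qquad P^*=\frac d2-\partial_s,\qquad M=PP^*=\frac{d^2}4-\partial_s^2.$$
The condition $\operatorname{div}u=0$ reads
$$\phi:=\operatorname{div}w=-Pa. \tag{5.3}$$
In particular $w(s)\in\mathcal W$ and $\|w(s)\|_{\mathcal W}\lesssim e^{\kappa|s|}$.

The derivative of $a\omega+w$ in a tangent direction $e$ equals
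$$(\partial_ea-w\cdot e)\,\omega+(ae+\nabla_ew).$$
Let $v=e^{-\nu s}(b\omega+z)$ have compact support in $s$. We use this formula and the identity $\nu^2=d^2/4-(d-1)$. Integrating by parts on $\mathbb R\times S^{d-1}$, we get
$$\int\nabla u:\nabla\bar v=\iint\Big[aM\bar b+w\cdot M\bar z-(d-2)w\cdot\bar z+\nabla a\cdot\nabla\bar b+\nabla w:\nabla\bar z+2a\operatorname{div}\bar z+2\phi\bar b\Big]. \tag{5.4}$$

**Step 2: an equation for $w$.** For $\zeta\in C_c^\infty(\mathbb R;\mathcal W)$ put
$$\varphi=\operatorname{div}\zeta,\qquad z=M\zeta,\qquad b=-P^*\varphi.$$
Then $Pb+\operatorname{div}z=0$, so $v$ is an admissible test field. By (5.3),
$$\iint aM\bar b=\iint\phi M\bar\varphi,\qquad\iint\nabla a\cdot\nabla\bar b=\iint\nabla\phi\cdot\nabla\bar\varphi,$$
$$\iint\big(2a\operatorname{div}\bar z+2\phi\bar b\big)=-2\iint\phi\,(P+P^*)\bar\varphi=-2d\iint\phi\bar\varphi.$$
Thus (5.4) becomes
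$$\int_{\mathbb R}\big[\mathfrak c(w,M^2\zeta)+\mathfrak a(w,M\zeta)+\mathfrak b(w,\zeta)\big]\,ds=0. \tag{5.5}$$
Fix $\kappa<\kappa'<d/2$. By a cut-off argument, (5.5) also holds when $\zeta$ and its derivatives are $O(e^{-\kappa'|s|})$.

**Step 3: inverting the symbol.** Let $\mathsf A,\mathsf B,\mathsf C$ be the operators on $\mathcal W$ that represent $\mathfrak a,\mathfrak b,\mathfrak c$. Put
$$Q(\xi)=\mu^2\mathsf C+\mu\mathsf A+\mathsf B,\qquad\mu=\frac{d^2}4-\xi^2.$$
In the strip $|\operatorname{Re}\xi|\le\kappa'$ we have $\operatorname{Re}\mu\simeq|\mu|\simeq1+|\xi|^2$. By Lemma 5.1, for $y\in\mathcal W$,
$$\operatorname{Re}(\mu^{-1}Q(\xi)y,y)_{\mathcal W}=\operatorname{Re}\mu\;\mathfrak c(y,y)+\mathfrak a(y,y)+\operatorname{Re}(\mu^{-1})\,\mathfrak b(y,y)\gtrsim|\mu|^{-1}\|y\|_{\mathcal W}^2.$$
Hence $Q(\xi)^{-1}$ exists, and it is holomorphic and bounded in the strip.

Given $y\in\mathcal W$ and $\chi\in C_c^\infty(\mathbb R)$, define
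$$\zeta(s)=\frac1{2\pi}\int_{\mathbb R}e^{i\tau s}\,\widehat\chi(\tau)\,Q(i\tau)^{-1}y\,d\tau.$$
Then $Q(\partial_s)\zeta=\chi y$. Shifting the contour shows that $\zeta$ and its derivatives are $O(e^{-\kappa'|s|})$. By (5.5),
$$\int_{\mathbb R}(w(s),\chi(s)y)_{\mathcal W}\,ds=0,$$
so $w=0$. Now (5.3) gives $a(s)=e^{-ds/2}a(0)$. Since $\kappa<d/2$, letting $s\to-\infty$ shows that $a=0$. ∎

### 5.2. The Neumann problem in a cone

The next fact is a known consequence of the Neumann eigenvalue bound for convex spherical domains, cf. [8]. We include a short proof that needs no smoothness.

**Lemma 5.6.** *Suppose $h\in W^{1,2}(K\cap B_\rho)$ for all $\rho$, and $\int_K\nabla h\cdot\nabla\varphi=0$ for all $\varphi\in C_c^\infty(\mathbb R^d)$. If $\int_{K\cap B_\rho}|\nabla h|^2=o(\rho^d)$ as $\rho\to\infty$, then $h$ is constant.*

*Proof.* Let $Y$ be a Neumann eigenfunction of the connected Lipschitz domain $\Gamma$, with eigenvalue $\gamma(\gamma+d-2)$, $\gamma\ge0$. The coefficient $\int_\Gamma h(r\omega)Y(\omega)\,d\omega$ solves an Euler equation and has finite energy near $r=0$. Hence it equals $c_Yr^\gamma$.

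Suppose $\gamma>0$. Let $f=r^\gamma Y$ and $d\sigma=e^{-|x|^2/2}\mathbf 1_K\,dx$. In polar coordinates one finds
$$\int f\,d\sigma=0,\qquad\int|\nabla f|^2d\sigma=\gamma\int|f|^2d\sigma.$$
By the Brascamp–Lieb inequality [2], the Gaussian measure restricted to a convex set satisfies the Poincaré inequality with constant $1$. So $\gamma\ge1$, and the growth assumption forces $c_Y=0$. ∎

### 5.3. Proof of Proposition 2.6

For $0<r\le R$ put
$$E(r)=(r^{-2}+|\lambda|)\,\langle u\rangle_{2,B(x,r)}^2,\qquad r_k=2^{-k}R,\qquad e_k=2^{-2\beta k}E(r_k).$$
Since $u$ vanishes on half of $B(x,R)$, the Poincaré inequality gives $e_0\lesssim\langle U\rangle^2_{2,B(x,R)}$. By Lemma 2.4, $\langle U\rangle^2_{2,B(x,r_{k+1})}\lesssim E(r_k)$. So it is enough to prove that $\sup_ke_k\le Ce_0$.

Call $k\ge1$ a *record* if $e_k>e_i$ for all $i<k$. We have $e_k\le2^{d+2}e_{k-1}$. Thus, if there are at most $N$ records, then $\sup_ke_k\le2^{(d+2)N}e_0$. It remains to bound the number of records in terms of $d,r_0,\theta,\beta$.

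By convexity, the density
$$\Theta(r)=r^{-d}|\Omega\cap B(x,r)|$$
is nonincreasing, and it is bounded by $|B_1|$. Call $k$ *$j$-regular* if
$$k>j,\qquad|\lambda|r_k^2\notin[2^{-j},2^j],\qquad\Theta(2^{-j}r_k)-\Theta(2^jr_k)\le1/j.$$
The sum over $k$ of the last differences is at most $2j|B_1|$. Hence at most $Cj^2$ indices fail to be $j$-regular.

Suppose that the number of records admits no uniform bound. Then for each $j$ there are a domain satisfying (1.3), a boundary point, a parameter and a solution for which some record $k$ is $j$-regular. Move the boundary point to the origin and rescale so that $r_k$ becomes $1$. We obtain convex domains $K_j$, parameters $\lambda_j\in\Sigma$ with $|\lambda_j|\notin[2^{-j},2^j]$, and $\lambda_j$-solutions $u_j$ in $B_{2^j}$. We normalize them by
$$\langle u_j\rangle_{2,B_1}=1. \tag{5.7}$$
The record property gives
$$(4^{-i}+|\lambda_j|)\,\langle u_j\rangle^2_{2,B_{2^i}}\le2^{-2\beta i}(1+|\lambda_j|),\qquad0\le i\le j. \tag{5.8}$$

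Each $K_j\cap B_1$ contains a ball of radius $r_0$. Along a subsequence, the sets $\overline{K_j}$ converge locally in the Hausdorff distance to the closure of a nonempty open convex set $K$ with $0\in\partial K$. Every compact subset of $K$ lies in $K_j$ for large $j$.

By $j$-regularity, $r^{-d}|K\cap B_r|$ does not depend on $r$. The open convex sets $r^{-1}K\cap B_1$ are nested and have equal measures, so they coincide. Thus $K$ is a cone. After passing to a further subsequence, one of two cases occurs.

#### 5.3.1. Case 1: $\lambda_j\to0$

By (5.8), $\langle u_j\rangle^2_{2,B_\rho}\lesssim\rho^{2-2\beta}$ for $1\le\rho\le2^j$. Lemma 2.4 then gives
$$\int_{B_\rho}|\nabla u_j|^2\lesssim\rho^{d-2\beta},\qquad1\le\rho\le2^{j-1}.$$
A subsequence converges weakly in $W^{1,2}_{\rm loc}(\mathbb R^d)$ and strongly in $L^2_{\rm loc}$. The limit satisfies all the hypotheses of Proposition 5.2, so it is zero. This contradicts (5.7).

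#### 5.3.2. Case 2: $|\lambda_j|\to\infty$

Now (5.8) and Lemma 2.4 give
$$\langle u_j\rangle^2_{2,B_\rho}+|\lambda_j|^{-1}\langle\nabla u_j\rangle^2_{2,B_\rho}\lesssim\rho^{-2\beta},\qquad1\le\rho\le2^{j-1}. \tag{5.9}$$
Along a subsequence, $u_j\rightharpoonup u$ in $L^2_{\rm loc}(\mathbb R^d)$. Divide the equation by $\lambda_j$ and let $j\to\infty$. We find that $u$ is orthogonal to $C^\infty_{c,\sigma}(K)$, so $u=\nabla h$ in $K$. Also, $u$ vanishes outside $K$ and is divergence-free in $\mathbb R^d$. By (5.9) and Lemma 5.6, $u=0$.

It remains to show that the convergence is strong. Let $\pi_j$ be the pressure on $D_j=K_j\cap B_2$, and put $p_j=\pi_j/\lambda_j$. By (2.3) and (5.9), the functions $p_j$ are bounded in $L^2$. By Bogovskii's theorem there are $v_j\in W_0^{1,2}(D_j)$ with $\operatorname{div}v_j=p_j$, bounded in $W_0^{1,2}(B_2)$. In particular, $\{v_j\}$ is precompact in $L^2$. From (2.2) and (5.9),
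$$\|p_j\|_2^2=\int u_j\cdot\bar v_j+\lambda_j^{-1}\int\nabla u_j:\nabla\bar v_j\longrightarrow0.$$

Take a nonnegative $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$, and use $v=\chi u_j$ in (2.2). Then
$$\int\chi|u_j|^2+\lambda_j^{-1}\int\chi|\nabla u_j|^2=\int p_j\,\bar u_j\cdot\nabla\chi-\lambda_j^{-1}\int\nabla u_j:(\bar u_j\otimes\nabla\chi)\longrightarrow0.$$
By (1.5), the modulus of the left side is at least $c_\theta\int_{B_1}|u_j|^2$. This contradicts (5.7) and completes the proof of Proposition 2.6. ∎
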